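\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Exceptional and signed $p$-adic $L$-functions of quadratic twists]
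{Exceptional and signed $p$-adic $L$-functions of quadratic twists and
points of $p$-adic height zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mazur, Tate and Teitelbaum conjectured that the $p$-adic $L$-function of an
elliptic curve of rank~$r$ over~$\Q$ vanishes to order exactly $r+1$ when
$p$ is a prime of split multiplicative reduction. In analytic rank one, what
is missing is the non-vanishing of a $p$-adic height. We prove the
conjectured order of vanishing for $100\%$ of the split quadratic twists of
a curve~$E$, provided that $p\ge5$, that $E[p]$ is irreducible, and that
$\Q(E[2])$ is not a cyclic cubic field. Under the last condition, we also
show that at an odd supersingular prime both signed $p$-adic $L$-functions
vanish to order exactly $r$ for $100\%$ of the twists with good reduction.

The main step is a count that works for every prime and every splitting of
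the Hodge filtration: all the twists together have only $O(H^2)$ non-torsion
points of N\'eron--Tate height at most $H$ and $p$-adic height zero. We
compare this with the size of a typical generator, using recent preprints on
the Birch and Swinnerton-Dyer formula and on Goldfeld's conjecture.
\end{abstract}
\maketitle

\section{Introduction}

When Mazur, Tate and Teitelbaum \cite{MTT} formulated a $p$-adic Birch and
Swinnerton-Dyer conjecture, they found that a prime $p$ of split
multiplicative reduction forces an extra zero. For such a prime they
predicted that
\begin{equation}\label{eq:MTT}
 \ord_{s=1}L_p(E,s)=1+\rk E(\Q).
\end{equation}
In analytic rank zero this follows, for $p\ge5$, from the formula of
Greenberg and Stevens \cite{GS} and the non-vanishing of the
$\mathcal L$-invariant \cite{BDGP}. In analytic rank one, Venerucci
\cite{Ven} and Disegni \cite{Dis} expressed $L_p''(E,1)$, under mild
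hypotheses, in terms of Schneider's $p$-adic height \cite{Sch} of a
generator. It is not known that this height is non-zero, so \eqref{eq:MTT}
has remained open in rank one.

The same difficulty arises at a supersingular prime. There, Pollack
\cite{Pol} and Sprung \cite{Spr12} constructed two signed $p$-adic
$L$-functions $L_\sharp(E,T)$ and $L_\flat(E,T)$, and one expects each to
vanish to order $\rk E(\Q)$ at $T=0$; see \cite{Spr15,Cas} for the
corresponding regulators. In analytic rank one, Kobayashi's $p$-adic
Gross--Zagier formula \cite{Kob} shows that at least one of them has a simple
zero. The reason is that two different $p$-adic heights cannot vanish at the
same non-torsion point. This argument says nothing about a prescribed
height with values in $\Q_p$. Bertrand's non-vanishing theorem \cite{Bert}
concerns ordinary primes of CM curves. Single curves can be treated
numerically, and families with a marked point can be studied by $p$-adic
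continuity \cite{Wut}. We know of no earlier density-one result for either
problem.

In this paper we solve both problems for almost all quadratic twists $E_d$ of
a fixed curve $E/\Q$. Here $d$ runs over the squarefree integers, and
\emph{almost all} means all but $o(X)$ of those with $|d|\le X$. We assume
that
\begin{equation}\tag{$*$}\label{eq:star}
 \Gal(\Q(E[2])/\Q)\not\simeq\Z/3\Z,
\end{equation}
which holds unless $E$ has square discriminant and no rational point of
order~$2$.

\begin{theorem}\label{thm:split}
Let $E$ satisfy \eqref{eq:star} and have split multiplicative reduction at
$p\ge5$, with $E[p]$ irreducible. Then for almost all $d$ that are squares in
$\Q_p$,
\[
 \ord_{s=1}L_p(E_d,s)=1+\rk E_d(\Q).
\]
\end{theorem}

These $d$ are the ones for which $E_d$ is again split multiplicative at $p$.
In the supersingular case we obtain the following:

\begin{theorem}\label{thm:ss}
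Let $E$ satisfy \eqref{eq:star} and have good supersingular reduction at an
odd prime~$p$. Then for almost all $d$ prime to $p$,
\[
 \ord_{T=0}L_\sharp(E_d,T)=\ord_{T=0}L_\flat(E_d,T)=\rk E_d(\Q).
\]
\end{theorem}

In particular neither function is identically zero. When $p=3$ and
$a_3=\pm3$, this proves \cite[Conjecture~6.15]{Spr12} for almost all twists
prime to $3$.

Both theorems come from a statement about heights. The splittings of the
Hodge filtration of $E$ are indexed by $c\in\overline{\Q}_p$, and each one
defines a cyclotomic $p$-adic height $h_c$ on every $E_d(\Q)$
(see \S\ref{ss:heights}).

\begin{theorem}\label{thm:height}
Let $E$ satisfy \eqref{eq:star}, let $p$ be any prime, and let
$c\in\overline{\Q}_p$. For almost all $d$, the quadratic form $h_c$ on
$E_d(\Q)$ modulo torsion has non-zero discriminant.
\end{theorem}

This in turn rests on a count, which needs no hypothesis on $E$ or $p$. We
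write $\hat h$ for the N\'eron--Tate height.

\begin{theorem}\label{thm:count}
Fix $E$, $p$ and $c$. For $H\ge1$, there are $O(H^2)$ pairs $(d,P)$ with
$P\in E_d(\Q)$ of infinite order, $\hat h(P)\le H$ and $h_c(P)=0$.
\end{theorem}

To deduce Theorem~\ref{thm:height}, we show that the generator of a typical
rank one twist has height $o(|d|^{1/2})$. This holds by a small power of
$\log|d|$, which is supplied by the Tamagawa numbers. Here we use two
results from 2026 preprints, the Birch and Swinnerton-Dyer formula in rank
one \cite{OA1} and Goldfeld's conjecture \cite{OA2}.
Theorems~\ref{thm:split}--\ref{thm:height} depend on them, and
Theorem~\ref{thm:count} does not. Our method does not reach the curves
excluded by \eqref{eq:star}, and it does not decide any individual twist.

Section~\ref{sec:count} proves Theorem~\ref{thm:count} by counting integral
points on a $p$-adic analytic curve that is invariant under a polynomial map.
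Section~\ref{sec:orders} bounds the heights of generators and deduces the
other theorems. The appendix proves the estimate for $L'(E_d,1)$ that we need.

\section{Points of $p$-adic height zero}\label{sec:count}

In this section we prove Theorem~\ref{thm:count}. As in quadratic Chabauty
\cite{BBM,EL}, we first control the local heights away from $p$, so that a
condition on the global height becomes an analytic equation at $p$. The
equation turns out to be the same for every twist.

\subsection{Notation}

The following notation is used throughout.
\begin{itemize}
\item $E$: an elliptic curve $y^2=f(x)=x^3+Ax+B$ with $A,B\in\Z$.
\item $\Delta=-16(4A^3+27B^2)$: the discriminant of this equation.
\item $E_d$: the twist $Y^2=X^3+Ad^2X+Bd^3$. We regard $E_d(\Q)$ as a subgroup
  of $E(\Q(\sqrt d))$ through $(x,y)=(X/d,Y/d^{3/2})$. Its non-zero points
  then have $x\in\Q$.
\item $\hat h$: the N\'eron--Tate height on $E(\overline\Q)$, normalised so
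  that it differs from the logarithmic Weil height of $x$ by a bounded
  function.
\item $\log_p$: the $p$-adic logarithm with $\log_pp=0$.
\item $z(P)$: the $p$-adic elliptic logarithm for $\omega=dx/2y$.
\item $w(P)=z(P)^2$. For $P\in E_d(\Q)$ this lies in $\Q_p$, and it is zero
  only if $P$ is torsion.
\item $\phi_n,\psi_n^2\in\Z[x]$: the division polynomials, so that
  $x(nP)=\phi_n(x)/\psi_n^2(x)$.
\end{itemize}
The polynomial $\phi_n$ is monic of degree $n^2$, and $\psi_n^2$ has degree
$n^2-1$. They have no common root in characteristic zero, nor modulo any
prime not dividing $\Delta$. We put
\[
 \Phi_n(a,b)=\bigl(b^{n^2}\phi_n(a/b),\ b^{n^2}\psi_n^2(a/b)\bigr),
\]
a pair of coprime forms of degree $n^2$ with integer coefficients.

\subsection{Heights and sigma functions}\label{ss:heights}

Let $\wp(z)\in z^{-2}+\Q[[z^2]]$ be the expansion of $x$ in terms of $z$. Let
$\sigma(z)=z+\cdots$ be the odd series with $(\log\sigma)''=-\wp$. Both
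$z^2\wp$ and $\sigma$ have positive $p$-adic radius of convergence
\cite{Bern}, and we have the classical identity
\begin{equation}\label{eq:sigma}
 \sigma(nz)^2=\sigma(z)^{2n^2}\psi_n^2(\wp(z)).
\end{equation}

We recall the description of $p$-adic heights from \cite{Bern} and
\cite[\S4]{SW}. Bernardi's height on $E_d(\Q)$ is a quadratic form $h_0$ with
values in $\Q_p$. For $P\neq O$ sufficiently close to $O$ at each prime
dividing $pd\Delta$, it is $\log_p$ of the denominator of $X(P)$ divided by
the square of the sigma function of $E_d$. That square is $\sigma(z(P))^2/d$.
For such $P$, the denominator $b$ of $x(P)$ is $|d|$ times the denominator of
$X(P)$. Hence $h_0(P)=\log_p\bigl(b/\sigma(z(P))^2\bigr)$.

The complements to the Hodge filtration in
$H^1_{\mathrm{dR}}(E_d/\overline\Q_p)=H^1_{\mathrm{dR}}(E/\overline\Q_p)$ are
the lines spanned by the classes $(x-c)\omega$ with $c\in\overline\Q_p$. Up
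to a normalising factor, the height attached to this line is
\begin{equation}\label{eq:hc}
 h_c(P)=h_0(P)-c\,w(P).
\end{equation}
If $c\notin\Q_p$, then $h_c$ vanishes only on torsion points. So for the rest
of this section we fix $c\in\Q_p$.

Define power series in $w=z^2$ by
\[
 V(w)=\sigma(z)^2\exp(cz^2)=w+\cdots,\qquad U(w)=\wp(z)V(w)=1+\cdots.
\]
By \eqref{eq:sigma},
\begin{equation}\label{eq:inv}
 \Phi_n\bigl(U(w),V(w)\bigr)=\bigl(U(n^2w),V(n^2w)\bigr).
\end{equation}
Fix an integer $k\ge2$ so large that $U(p^kt)$ and $V(p^kt)/(p^kt)$ lie in
$\Z_p[[t]]$. We also require that every $P\ne O$ with $|x(P)|_p>p^k$ satisfies
\begin{equation}\label{eq:near}
 |w(P)|_p=|x(P)|_p^{-1},\qquad x(P)=U(w(P))/V(w(P)),
\end{equation}
which holds for large $k$. We call a non-zero point $P\in E_d(\Q)$
\emph{admissible} if $|x(P)|_p>p^k$ and $|x(P)|_\ell>1$ for all
$\ell\mid\Delta$. No condition is imposed at the other primes dividing $d$.

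\begin{lemma}\label{lem:adm}
\leavevmode
\begin{enumerate}
\item There is an integer $m\ge1$, independent of $d$, such that $mP$ is
admissible for every $P\in E_d(\Q)$ of infinite order.
\item If $P$ is admissible and $x(P)=a/b$ in lowest terms, then
\[
 h_c(P)=\log_p\bigl(b/V(w(P))\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\ell\mid p\Delta$, let $K_\ell$ be the compositum of the quadratic
extensions of $\Q_\ell$. It is finite over $\Q_\ell$, so $E(K_\ell)$ is
compact, and it contains every $E_d(\Q)$. The points satisfying the condition
at $\ell$, together with $O$, form an open subgroup. Take $m$ to be the
product of the indices.

(2) By \eqref{eq:near}, $P$ has infinite order. We claim that the two
coordinates of $\Phi_n(a,b)$ are coprime. If $\ell\mid b$, the first one is
congruent to $a^{n^2}\not\equiv0$ modulo $\ell$. If $\ell\nmid b$, then
$\ell\nmid\Delta$ by admissibility, so $a/b$ is not a common root of $\phi_n$
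and $\psi_n^2$ modulo $\ell$.

The denominator of $x(nP)$ is therefore $\pm b^{n^2}\psi_n^2(x(P))$. By
\eqref{eq:inv} we also have $V(w(nP))=V(w(P))^{n^2}\psi_n^2(x(P))$. So both
sides of the formula are multiplied by $n^2$ when $P$ is replaced by $nP$.
For suitable $n$, the point $nP$ is as close to $O$ as we wish at all primes
dividing $pd\Delta$. The formula then holds for $nP$ by the definition of
$h_c$.
\end{proof}

\subsection{An invariant analytic curve}\label{ss:curve}

Suppose that $P$ is admissible, that $x(P)=a/b$ in lowest terms, and that
$h_c(P)=0$. By \eqref{eq:near}, $w(P)=p^kt$ with $t\in p\Z_p$, and
$b/V(w(P))$ is a $p$-adic unit. Its logarithm is zero, so it is a root of
unity $\zeta\in\Z_p$. Thus the integral point $(a,b)$ lies on the set
\begin{equation}\label{eq:Gamma}
 \Gamma=\gamma(p\Z_p),\qquad
 \gamma(t)=\bigl(\zeta U(p^kt),\ \zeta V(p^kt)\bigr)\in\Z_p[[t]]^2.
\end{equation}

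We now fix one of the finitely many $\zeta$, and put $n=2p-1$ and
$\Phi=\Phi_n$. Then $\zeta^{n^2}=\zeta$, so \eqref{eq:inv} gives
$\Phi(\gamma(t))=\gamma(n^2t)$. The first coordinate of $\gamma(t)$ is a
unit. The ratio of the second coordinate to the first is a series in
$p^k(t+t^2\Z_p[[t]])$, and so it is injective on $p\Z_p$. We conclude that:
\begin{enumerate}
\item[(a)] each line through the origin meets $\Gamma$ at most once;
\item[(b)] $\Phi$ maps $\Gamma$ injectively into itself.
\end{enumerate}
Our task is to bound the size of
\[
 \Gamma(H)=\{(a,b)\in\Gamma\cap\Z^2:\ |a|,|b|\le\exp(H)\}.
\]

\subsection{Orbits of algebraic curves}

A \emph{curve} will mean a closed curve in the affine plane that is defined
and irreducible over $\Q$. We call it \emph{conical} if it is geometrically a
union of lines through the origin. The map $\Phi$ is finite, so it sends
curves onto curves.

\begin{lemma}\label{lem:orbit}
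If $C$ is not conical, then the curves $\Phi^j(C)$ for $j\ge0$ are distinct.
\end{lemma}

\begin{proof}
The preimage under $\Phi$ of a line through the origin is a union of such
lines, so no $\Phi^j(C)$ is conical. Suppose that two of these curves
coincide. Then some iterate $\Phi^r$ with $r\ge1$ maps a geometric component
of one of them onto itself. Let $Y$ be the smooth projective model of this
component, and let $g\colon Y\to Y$ be the induced map.

The function $\xi=a/b$ is non-constant on $Y$, and
$\xi\circ g=\Lambda\circ\xi$, where $\Lambda$ is the map
$x(P)\mapsto x(n^rP)$. Hence $\deg g=n^{2r}$. Multiplication by $n$ on $E$ is
\'etale and $x$ has degree $2$, so all iterates of $\Lambda$ have
ramification indices at most $2$. Since $\xi\circ g^s=\Lambda^s\circ\xi$, all
iterates of $g$ have ramification indices at most $2\deg\xi$.

Let $S\subset Y$ be the finite, non-empty set of poles of $a$ and $b$. Since
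$\Phi$ is polynomial, $(g^s)^{-1}(S)\subseteq S$. As $g^s$ is surjective,
every point of $S$ has exactly one preimage. The ramification index there is
$n^{2rs}$, which is a contradiction for large $s$.
\end{proof}

\subsection{Two auxiliary polynomials}

For $L\ge1$ there are $M=\binom{L+2}{2}$ monomials in $a,b$ of degree at most
$L$. Evaluating them at $M$ points of $\Gamma(H)$ gives an integer matrix
whose determinant $\delta$ satisfies
\begin{equation}\label{eq:size}
 |\delta|\le\exp\bigl(M(\log M+LH)\bigr).
\end{equation}
If all these determinants vanish, then a non-zero polynomial in $\Z[a,b]$ of
degree at most $L$ vanishes on $\Gamma(H)$. We use this observation twice.

\begin{lemma}\label{lem:first}
For $H\ge1$, a non-zero polynomial in $\Z[a,b]$ of degree at most $19H$
vanishes on $\Gamma(H)$.
\end{lemma}

\begin{proof}
Take $L=\lceil18H\rceil$. The entries of the matrix are $f_i(t_j)$ with
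$f_i\in\Z_p[[t]]$ and $t_j\in p\Z_p$. Expand each $f_i$ in powers of $t$. Only
choices of $M$ distinct exponents contribute to the determinant, so
$p^{M(M-1)/2}$ divides $\delta$. Now $M-1\ge L^2/2$ and $\log M\le2L$, which
give
\[
 \tfrac12(M-1)\log p\ \ge\ \tfrac14L^2\log2\ >\ 3LH\ \ge\ \log M+LH.
\]
By \eqref{eq:size}, $\delta=0$.
\end{proof}

The second lemma says that a single curve with many points on $\Gamma$ forces
\emph{all} the integral points of bounded height onto a curve of comparable
degree.

\begin{lemma}\label{lem:second}
Let $H\ge1$, and suppose that a curve of degree $D$ contains $Z\ge24DH$
distinct points of $\Gamma$. Then a non-zero polynomial in $\Z[a,b]$ of degree
at most $2D$ vanishes on $\Gamma(H)$.
\end{lemma}

\begin{proof}
Let $F\in\Z[a,b]$ be a primitive equation of the curve. The series
$F(\gamma(t))$ has distinct zeros $t_1,\dots,t_Z\in p\Z_p$, so it is divisible
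by $\prod_i(t-t_i)$ in $\Z_p[[t]]$. Hence $F\equiv0\pmod{p^Z}$ at every point
of $\Gamma$.

Take $L=2D$, so that $M=(2D+1)(D+1)$. By Gauss's lemma, the multiples of $F$
form a saturated sublattice in the lattice of integer polynomials of degree
at most $2D$. Its rank is $\binom{D+2}{2}\ge M/4$. After a unimodular change
of basis, at least $M/4$ rows of the matrix are therefore divisible by $p^Z$.
So if $\delta\ne0$, then
\[
 \log|\delta|\ \ge\ \tfrac14MZ\log2\ >\ 4MDH.
\]
Since $\log M\le2D$, this contradicts \eqref{eq:size}.
\end{proof}

\subsection{Counting}

We can now bound the number of points of $\Gamma(H)$ on one curve.

\begin{prop}\label{prop:curve}
There is a constant $K$ such that every curve $C$ of degree $D$ satisfies
$\#(C\cap\Gamma(H))\le KD(H+D)$ for all $H\ge1$.
\end{prop}

\begin{proof}
By (b), there is a constant $K_0\ge1$ such that
$\Phi^j(\Gamma(H))\subseteq\Gamma(K_0H)$ for $j=0,1,2$ and all $H\ge1$. Put
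$Z=\#(C\cap\Gamma(H))$. If $C$ is conical, then $Z\le D$ by (a). So we may
assume that $C$ is not conical, and also that $Z\ge24K_0DH$.

The three curves $C_j=\Phi^j(C)$ for $j=0,1,2$ are distinct by
Lemma~\ref{lem:orbit}. By (b), each contains at least $Z$ points of $\Gamma$.
Let $D_*\le D$ be the least of their degrees. Apply Lemma~\ref{lem:second} to
a curve $C_j$ of degree $D_*$, with $K_0H$ in place of $H$. We obtain a
non-zero $G\in\Z[a,b]$ of degree at most $2D_*$ that vanishes on
$\Gamma(K_0H)$.

The three curves have total degree at least $3D_*$, so there is a $j$ for
which $G$ does not vanish identically on $C_j$. Then $G\circ\Phi^j$ does not
vanish identically on $C$. It has degree at most $2n^4D$, and it vanishes on
$C\cap\Gamma(H)$. B\'ezout's theorem gives $Z\le2n^4D^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Lemma~\ref{lem:first}, $\Gamma(H)$ is covered by curves of total degree at
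most $19H$. Summing Proposition~\ref{prop:curve} over these curves gives
$\#\Gamma(H)=O(H^2)$.

Let $(d,P)$ be as in the theorem. Then $mP$ is admissible, $h_c(mP)=0$, and
$x(mP)=a/b$ has Weil height $O(H)$. By \S\ref{ss:curve}, the point $(a,b)$
lies in $\Gamma(O(H))$ for one of finitely many $\zeta$. So there are
$O(H^2)$ possibilities for $x(mP)$, and each comes from at most $m^2$ values
of $x(P)$. Finally, $x(P)$ determines $d$, as the squarefree part of
$f(x(P))$, and it determines $P$ up to sign.
\end{proof}

\subsection{Relation to other work}

Lemma~\ref{lem:first} is the determinant method of Bombieri and Pila
\cite{BP}, in the $p$-adic form due to Heath-Brown \cite{HB02}. For a general
transcendental function one gets a quadratic bound only along a sequence of
heights, as in the work of Surroca \cite{Sur}. A bound for every $H$ usually
requires an estimate for the number of zeros of the auxiliary function.
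Combining an endomorphism with B\'ezout's theorem is a familiar device in such
estimates. Here Lemma~\ref{lem:second} lets us apply it directly to the
integral points. As a result, we need only that $\sigma(z)^2\exp(cz^2)$
converges on some disc. This matters for Theorems~\ref{thm:split}
and~\ref{thm:ss}, where that function need not have integral coefficients in a
parameter of the formal group.

\section{On orders of vanishing}\label{sec:orders}

We now apply Theorem~\ref{thm:count} to the generators of the rank one
twists.

\subsection{From $L$-values to generators}

By Gross--Zagier and Kolyvagin \cite{GZ,Kol}, an elliptic curve over $\Q$ of
analytic rank $r\le1$ has Mordell--Weil rank $r$ and finite Tate--Shafarevich
group. We also use the following two results.

\begin{theorem}[{\cite{OA1}}]\label{thm:BSD}
Let $E'/\Q$ have analytic rank one, and let $P$ generate $E'(\Q)$ modulo
torsion. With $\Omega(E')$ the real period and $c_\ell(E')$ the Tamagawa
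numbers,
\[
 L'(E',1)=\frac{\Omega(E')\,\hat h(P)\,\#\Sha(E')\,\prod_\ell c_\ell(E')}
 {(\#E'(\Q)_{\mathrm{tors}})^2}.
\]
\end{theorem}

\begin{theorem}[{\cite{OA2}}]\label{thm:Goldfeld}
For every $E/\Q$, the twists of analytic rank zero and those of analytic rank
one each have density $1/2$ among the squarefree $d$, ordered by $|d|$.
\end{theorem}

When $E_d$ has analytic rank one, let $P_d$ be a generator modulo torsion. The
N\'eron differential of $E_d$ is a non-zero integer multiple of
$dX/2Y=\omega/\sqrt d$, so $\Omega(E_d)\gg|d|^{-1/2}$. The torsion subgroup
has bounded order. Theorem~\ref{thm:BSD} therefore gives
\begin{equation}\label{eq:gen}
 \hat h(P_d)\ll\frac{|d|^{1/2}L'(E_d,1)}{\prod_\ell c_\ell(E_d)}.
\end{equation}

\subsection{The size of a typical generator}

Radziwi\l\l\ and Soundararajan \cite{RS} compared central values with Tamagawa
numbers in order to study $\Sha$ in rank zero. We make the same comparison in
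rank one; see \cite{DR,Wong,Hua} for related conjectures and results.

Let $\tau$ be the average of $\log(1+\#\{\text{roots of $f$ fixed by }g\})$
over $g\in\Gal(\Q(E[2])/\Q)$. Its values are as follows:
\[
\begin{array}{c|cccc}
 \Gal(\Q(E[2])/\Q)&1&\Z/2\Z&S_3&\Z/3\Z\\ \hline
 \tau/\log2&2&3/2&5/6&2/3
\end{array}
\]
Since $\frac56\log2=0.577\ldots$ and $\frac23\log2=0.462\ldots$, condition
\eqref{eq:star} says precisely that $\tau>1/2$.

\begin{prop}\label{prop:gen}
Let $\epsilon>0$. For almost all $d$ such that $E_d$ has analytic rank one,
\[
 \hat h(P_d)\le|d|^{1/2}(\log|d|)^{1/2-\tau+\epsilon}.
\]
\end{prop}

\begin{proof}
If $\ell\mid d$ and $\ell\nmid\Delta$, then Tate's algorithm shows that $E_d$
has type $\mathrm I_0^*$ at $\ell$ and that $c_\ell(E_d)=1+\rho(\ell)$, where
$\rho(\ell)$ is the number of roots of $f$ modulo $\ell$. By Chebotarev's
theorem,
\[
 \sum_{\ell\le X}\frac{\log(1+\rho(\ell))}{\ell}=(\tau+o(1))\log\log X.
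\]
Apply the Tur\'an--Kubilius inequality to the additive function
$\sum_{\ell\mid d,\ \ell\nmid\Delta}\log(1+\rho(\ell))$. It shows that
$\prod_\ell c_\ell(E_d)\ge(\log|d|)^{\tau-\epsilon/3}$ for almost all $d$. By
Proposition~\ref{prop:Lprime} in the appendix,
$L'(E_d,1)\le(\log|d|)^{1/2+\epsilon/3}$ for almost all $d$ with root number
$-1$. Now use \eqref{eq:gen}.
\end{proof}

\subsection{Split multiplicative primes}

We next identify the heights that govern the two kinds of $p$-adic
$L$-function.

\begin{lemma}\label{lem:split}
Let $E$ have split multiplicative reduction at $p\ge5$, with $E[p]$
irreducible. There is a $c\in\Q_p$ such that the following holds whenever $d$
is a square in $\Q_p$.
\begin{enumerate}
\item If $E_d$ has analytic rank zero, then $\ord_{s=1}L_p(E_d,s)=1$.
\item If $E_d$ has analytic rank one and $h_c(P_d)\ne0$, then
$\ord_{s=1}L_p(E_d,s)=2$.
\end{enumerate}
\end{lemma}

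\begin{proof}
Our identification of $E_d$ with $E$ is defined over $\Q_p$. So the two
curves have the same Tate parameter $q$, and
$\mathcal L=\log_p(q)/\ord_p(q)$ is non-zero by \cite{BDGP}. We have
$L_p(E_d,1)=0$ and $L_p'(E_d,1)=\mathcal L\cdot L(E_d,1)/\Omega(E_d)$ by
\cite{GS}. This proves (1).

Suppose that $E_d$ has analytic rank one. The module $E_d[p]$ is irreducible,
so \cite[Theorems~A and~D]{Ven} apply. They state that $L_p(E_d,s)$ vanishes
to order at least two at $s=1$, and that
\[
 L_p''(E_d,1)\in\Q^\times\cdot\mathcal L\cdot
 \langle P_d,P_d\rangle^{\mathrm{Sch}},
\]
where the pairing is Schneider's. By Werner's formula (\cite{Wer}; see
\cite[\S4.2]{SW}), Schneider's height is, up to normalisation, Bernardi's
height plus a multiple of the square of the elliptic logarithm. The added
term is determined by the curve over $\Q_p$. So this height is a non-zero
multiple of $h_c$ for a constant $c$ that does not depend on $d$.
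\end{proof}

\subsection{Supersingular primes}

\begin{lemma}\label{lem:ss}
Let $E$ have good supersingular reduction at an odd prime $p$. There is a
finite set $\Sigma\subset\overline\Q_p$ such that the following holds whenever
$p\nmid d$.
\begin{enumerate}
\item If $E_d$ has analytic rank zero, then $L_\sharp(E_d,0)$ and
$L_\flat(E_d,0)$ are non-zero.
\item If $E_d$ has analytic rank one and $h_c(P_d)\ne0$ for all $c\in\Sigma$,
then $L_\sharp(E_d,T)$ and $L_\flat(E_d,T)$ have simple zeros at $T=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may fix the class of $d$ in $\Q_p^\times/\Q_p^{\times2}$. This fixes
$a_p=a_p(E_d)$ and the roots $\alpha\neq\beta$ of $t^2-a_pt+p$. It also fixes
the two eigenlines of Frobenius, viewed in
$H^1_{\mathrm{dR}}(E/\overline\Q_p)$. Neither is the Hodge line, because
$\alpha\notin\Q_p$. By \cite[\S2]{Spr15},
\[
 \bigl(L_\sharp(E_d,0),L_\flat(E_d,0)\bigr)
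 =(-a_p^2+2a_p+p-1,\ 2-a_p)\cdot L(E_d,1)/\Omega(E_d).
\]
Either $a_p=0$, or $p=3$ and $a_p=\pm3$. In each case both coefficients are
non-zero, which proves (1).

For (2), let $L_\alpha$ and $L_\beta$ be the classical $p$-adic $L$-functions
of $E_d$. Then
\begin{equation}\label{eq:log}
 (L_\alpha,L_\beta)=(L_\sharp,L_\flat)\cdot\mathrm{Log}(T),
\end{equation}
where $\mathrm{Log}(T)$ is a matrix of analytic functions that depends only
on $p$, $\alpha$ and $\beta$ and is invertible at $T=0$
\cite[\S2, \S4.3]{Spr15}. By interpolation, $L_\alpha(0)=L_\beta(0)=0$.
Kobayashi's formula \cite[Corollary~1.3]{Kob} gives
\[
 L_\alpha'(0)=r_d\,(1-\alpha^{-1})^2\,h_{c_\alpha}(P_d),\qquad
 L_\beta'(0)=r_d\,(1-\beta^{-1})^2\,h_{c_\beta}(P_d).
\]
Here $c_\alpha\ne c_\beta$ correspond to the two eigenlines. The factor $r_d$
is the non-zero rational number $L'(E_d,1)/(\Omega(E_d)\hat h(P_d))$, up to a
fixed normalising constant.

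Let $\bullet\in\{\sharp,\flat\}$. Evaluating \eqref{eq:log} and its derivative
at $T=0$, we find that $L_\bullet(0)=0$ and
\[
 L_\bullet'(0)=r_d\bigl(v_1h_{c_\alpha}(P_d)+v_2h_{c_\beta}(P_d)\bigr)
\]
for a vector $(v_1,v_2)\ne(0,0)$ that does not depend on $d$. We now use
\eqref{eq:hc}. If $v_1+v_2=0$, then
$L_\bullet'(0)=r_dv_1(c_\beta-c_\alpha)w(P_d)$, which is non-zero. Otherwise
\[
 L_\bullet'(0)=r_d(v_1+v_2)\,h_c(P_d),\qquad
 c=\frac{v_1c_\alpha+v_2c_\beta}{v_1+v_2},
\]
and we put this $c$ in $\Sigma$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:split}, \ref{thm:ss}
and~\ref{thm:height}}

Assume \eqref{eq:star}, and choose $\eta>0$ with $\eta<\tau-1/2$. Consider the
$d$ with $X^{1/2}\le|d|\le X$. By Theorem~\ref{thm:Goldfeld} and
Proposition~\ref{prop:gen}, for all but $o(X)$ of them either $E_d$ has
analytic rank zero, or it has analytic rank one and
\[
 \hat h(P_d)\ll X^{1/2}(\log X)^{-\eta}.
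\]
In the first case there is nothing to prove. By Theorem~\ref{thm:count}, the
number of $d$ in the second case with $h_c(P_d)=0$ is
$O\bigl(X(\log X)^{-2\eta}\bigr)=o(X)$. This proves
Theorem~\ref{thm:height}.

Theorem~\ref{thm:split} follows from Theorem~\ref{thm:height},
Theorem~\ref{thm:Goldfeld} and Lemma~\ref{lem:split}.
Theorem~\ref{thm:ss} follows in the same way from Lemma~\ref{lem:ss}, since
$\Sigma$ is finite. \qed

\begin{remark}
If $E_d$ has a second prime of multiplicative reduction, then Disegni
\cite[Theorem~A]{Dis} proves the conjectured formula for the Taylor
coefficient of order $1+\rk E_d(\Q)$ in analytic rank at most one.
Theorem~\ref{thm:split} shows that this is almost always the leading
coefficient.
\end{remark}

\begin{remark}
If $\Q(E[2])$ is a cyclic cubic field, our argument bounds the number of
exceptions only by $X(\log X)^{1-2\tau+\epsilon}$, where
$1-2\tau=0.075\ldots$. This is worse than the trivial bound. A saving of
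$(\log H)^{0.08}$ in Theorem~\ref{thm:count} would remove
condition~\eqref{eq:star}.
\end{remark}

\appendix

\section{The typical size of the central derivative}

This appendix proves the following bound, which was used in
Proposition~\ref{prop:gen}.

\begin{prop}\label{prop:Lprime}
Let $E/\Q$ be an elliptic curve and let $\epsilon>0$. For almost all $d$ such
that $E_d$ has root number $-1$, we have
$L'(E_d,1)\le(\log|d|)^{1/2+\epsilon}$.
\end{prop}

The method is that of Radziwi\l\l\ and Soundararajan \cite{RS}, who prove a
sharper result for central values. Hua \cite{Hua} has applied it to
derivatives under a Heegner hypothesis. We need every residue class of $d$,
so we give a proof. We may assume that $\epsilon<1$, and we write
$e(\theta)=\exp(2\pi i\theta)$.

\subsection{Set up}

Let $N$ be the conductor of $E$, and let $Q$ be divisible by $8N$ and by all
primes below $100$. Every squarefree integer is the product of a divisor of
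$Q$, of either sign, and an integer that is prime to $Q$ and congruent to $1$
modulo $4$. So we may replace $E$ by finitely many twists, enlarging $Q$ by
powers of the same primes, and consider only sets
\[
 \cD=\{d\text{ squarefree}:\ d\equiv d_0\bmod Q,\ \kappa d>0\},
\]
where $\kappa=\pm1$, $(d_0,Q)=1$ and $d_0\equiv1\bmod4$. Put
$\chi_d=\leg{d}{\cdot}$ and $\lambda(n)=a_n(E)/\sqrt n$. For $d\in\cD$, the
curve $E_d$ has conductor $Nd^2$. Its root number is constant on $\cD$, and
we assume that it is $-1$.

The functional equation gives $L'(E_d,1)=\mathcal A(d)$ for $d\in\cD$, where
\[
 \mathcal A(d)=2\sum_{n\ge1}\frac{\lambda(n)\chi_d(n)}{\sqrt n}
 W\Bigl(\frac n{|d|}\Bigr)
\]
and
\[
 W(\xi)=\frac1{2\pi i}\int_{(1)}\Gamma(1+s)
 \Bigl(\frac{\sqrt N}{2\pi\xi}\Bigr)^{s}\frac{ds}{s^2}
 =\int_{2\pi\xi/\sqrt N}^\infty\exp(-y)\frac{dy}y.
\]
We use the same formula to define $\mathcal A(d)$ for all
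$d\equiv d_0\bmod Q$.

To describe averages of $\chi_d$, take independent random variables
$\bX(\ell)$ for $\ell\nmid Q$. Each is $0$ with probability $1/(\ell+1)$, and
is otherwise $\pm1$ with equal probabilities. Put
$\bX(\ell)=\chi_{d_0}(\ell)$ for $\ell\mid Q$, and extend $\bX$ completely
multiplicatively. For $u\ge1$ prime to $Q$, define
\begin{align*}
 L_\ell(s)&=\sum_{j\ge0}\lambda(\ell^j)\bX(\ell)^j\ell^{-j(1/2+s)},\\
 Z_u(s)&=\sum_{n\ge1}\frac{\lambda(n)\,\EE[\bX(nu)]}{n^{1/2+s}}
 =\prod_\ell\EE\bigl[L_\ell(s)\bX(\ell)^{\ord_\ell u}\bigr].
\end{align*}
For $\ell\nmid Qu$ and $\Re s\ge-1/8$, the factor at $\ell$ is
$1+\lambda(\ell^2)\ell^{-1-2s}+O(\ell^{-3/2})$. So on this half-plane $Z_u(s)$
is the entire function $L(1+2s,\Sym^2E)$, in its analytic normalisation,
times a holomorphic function that is $O(u)$.

\subsection{A twisted first moment}

Fix a smooth function $\Psi\ge0$ supported in $[1/2,3]$ and equal to $1$ on
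$[1,2]$. Put
\[
 G(s)=\frac2Q\prod_{\ell\nmid Q}(1-\ell^{-2})\cdot\Gamma(1+s)
 \Bigl(\frac{\sqrt N}{2\pi}\Bigr)^{s}\int_0^\infty\Psi(y)y^s\,dy.
\]

\begin{lemma}\label{lem:moment}
There are constants $\delta,C>0$ such that, for $u$ prime to $Q$,
\[
 \sum_{d\in\cD}L'(E_d,1)\chi_d(u)\Psi\Bigl(\frac{|d|}X\Bigr)
 =X\Res_{s=0}\frac{X^sG(s)Z_u(s)}{s^2}+O(u^CX^{1-\delta}).
\]
\end{lemma}

\begin{proof}
We sum $\mathcal A(d)\chi_d(u)\Psi(\kappa d/X)$ over all
$d\equiv d_0\bmod Q$, with the weight $\sum_{r^2\mid d}\mu(r)$. Let
$R=X^\eta$ for a small constant $\eta>0$.

\emph{Terms with $r>R$.} Write $d=d_1j^2$ with $d_1$ squarefree, so that
$r\mid j$. The Dirichlet series underlying $\mathcal A(d)$ is
$L(E_{d_1},1+s)$ with the Euler factors at the primes dividing $j$ removed.
Heath-Brown's quadratic large sieve \cite{HB95} gives the standard bound
\[
 \sum_{|d_1|\le Y}|L(E_{d_1},1+s)|\ll_\theta
 \bigl(Y(1+|s|)\bigr)^{1+\theta}\qquad(\Re s\ge0,\ \theta>0);
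\]
see \cite[Corollary~2.5]{SY} and \cite{RS}. Move the integral defining $W$ to
$\Re s=\theta$ and sum over $j>R$. These terms contribute
$O(X^{1+O(\theta)}/R)$, which is acceptable for small $\theta$.

\emph{Poisson summation.} Now fix $r\le R$ prime to $Q$, and write $d=r^2h$.
Then $h$ runs over a class $b$ modulo $Q$. Write the index of summation in
$\mathcal A(d)$ as $n'n$, with $n'$ composed of primes dividing $Q$ and $n$
prime to $Q$, and put $m=nu$. Then $\chi_d(n'nu)=\chi_{d_0}(n')\leg hm$ if
$(r,m)=1$, and it is zero otherwise. Define
\[
 \tau_k(m)=\sum_{v\bmod m}\leg vm e\Bigl(\frac{kv}m\Bigr),\qquad
 I(v,\xi)=\int_0^\infty W\Bigl(\frac vy\Bigr)\Psi(y)e(-y\xi)\,dy.
\]
With $\bar m$ the inverse of $m$ modulo $Q$, Poisson summation gives
\begin{multline}\label{eq:poisson}
 \sum_{h\equiv b\bmod Q}\leg hm W\Bigl(\frac{n'n}{r^2|h|}\Bigr)
 \Psi\Bigl(\frac{\kappa r^2h}X\Bigr)\\
 =\frac{X}{Qr^2m}\leg Qm\sum_{k\in\Z}e\Bigl(\frac{kb\bar m}Q\Bigr)\tau_k(m)\,
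 I\Bigl(\frac{n'n}X,\frac{\kappa kX}{Qr^2m}\Bigr).
\end{multline}
For every $J>0$, the functions $I$, $v\,\partial_vI$ and $\xi\,\partial_\xi I$
are
\begin{equation}\label{eq:decay}
 O_J\bigl((1+|\log v|)(1+v)^{-J}(1+|\xi|)^{-J}\bigr).
\end{equation}

\emph{The term $k=0$.} The sum $\tau_0(m)$ is $\varphi(m)$ if $m$ is a square,
and zero otherwise. Extending the sum over $r$ to infinity costs
$O(X^{1+\theta}/R)$. Since
\[
 \frac{\varphi(m)}m\sum_{(r,Qm)=1}\frac{\mu(r)}{r^2}
 =\prod_{\ell\nmid Q}(1-\ell^{-2})\prod_{\ell\mid m}\frac\ell{\ell+1},
\]
the result is $\frac X{2\pi i}\int_{(1)}X^sG(s)Z_u(s)s^{-2}\,ds$. Moving the
line to $\Re s=-1/8$ gives the stated residue, with error $O(uX^{7/8})$.

\emph{The terms $k\ne0$.} By \eqref{eq:decay}, we may restrict to
\begin{equation}\label{eq:range}
 \frac{X^{1-3\eta}}{Qu}\le n\le\frac{X^{1+\eta}}{n'},\qquad
 |k|\le QuX^{4\eta}.
\end{equation}
Write $m=m_1m_2$, with $m_1$ composed of primes dividing $k$ and $m_2$ prime
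to $k$. The sum $\tau_k(\ell^j)$ vanishes unless $\ell^{j-1}\mid k$. So
$\tau_k(m)=0$ unless $m_1\mid k^2$ and $m_2$ is squarefree, and in that case
\[
 \frac{\tau_k(m)}{\sqrt m}=\leg{m_1}{m_2}\leg{m_2}{m_1}
 \frac{\tau_k(m_1)}{\sqrt{m_1}}\leg k{m_2}\varepsilon(m_2).
\]
Here $\varepsilon(m_2)$ is $1$ or $i$ according as $m_2\equiv1$ or $3$ modulo
$4$. The right side has absolute value at most $|k|$. Both it and the
condition $m_1\mid k^2$ depend only on $m$ modulo $4|k|^3$. Define
\[
 g(n)=\leg Qm e\Bigl(\frac{kb\bar m}Q\Bigr)\frac{\tau_k(m)}{\sqrt m}
 \quad\text{if }(m,Qr)=1,
\]
and $g(n)=0$ otherwise. We have shown that
\[
 g(n)=g_1(n)\sum_{j^2\mid n,\ (j,ku)=1}\mu(j),
\]
where $|g_1|\le|k|$ and $g_1$ has period $T=Qru|k|^3$.

Recall that $\sum_{n\le y}\lambda(n)e(n\vartheta)\ll y^{1/2}\log2y$, uniformly
in $\vartheta$ \cite[Theorem~5.3]{Iwa}. For $j\le y^{1/8}$, we expand the
restriction of $g_1$ to the multiples of $j^2$ in additive characters modulo
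$Tj^2$. The absolute values of the coefficients have sum at most
$|k|T^{1/2}j$. For $j>y^{1/8}$, we use $\lambda(n)\ll n^\theta$. Together
these give
\[
 \sum_{n\le y}\lambda(n)g(n)\ll|k|T^{1/2}y^{9/10}.
\]
By \eqref{eq:poisson}, the sum over $n$ that we must bound is
$\sum\lambda(n)g(n)n^{-1}I(\cdot,\cdot)$. We apply partial summation in the
range \eqref{eq:range}, using \eqref{eq:decay}. We then sum over $k$, $r$ and
$n'$, noting that $\sum|\lambda(n')|/\sqrt{n'}$ converges. The total is
$O(u^CX^{9/10+C\eta})$ for an absolute constant $C$. A small choice of $\eta$
completes the proof.
\end{proof}

\subsection{Mollifying}

Put $z=\exp((\log X)^{1-\epsilon})$ and
$\nu=2\lceil(\log X)^{\epsilon/2}\rceil$, and define
\[
 S(d)=\sum_{\ell\le z,\ \ell\nmid Q}\frac{\lambda(\ell)\chi_d(\ell)}{\sqrt\ell},
 \qquad M(d)=\sum_{j=0}^{\nu}\frac{(-S(d))^j}{j!}.
\]
Since $\nu$ is even, Taylor's formula gives
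\begin{equation}\label{eq:positive}
 M(d)\ge\min\{1,\exp(-S(d))\}.
\end{equation}

\begin{lemma}\label{lem:mollified}
We have $\sum_{d\in\cD}L'(E_d,1)M(d)\Psi(|d|/X)\ll
X(\log X)^{(1+\epsilon)/2}$.
\end{lemma}

\begin{proof}
Let $\mathbf S$ and $\mathbf M$ be defined like $S(d)$ and $M(d)$, with $\bX$
in place of $\chi_d$. Put $L^*(s)=\prod_{\ell\le z,\ \ell\nmid Q}L_\ell(s)$.
We can write $M(d)=\sum_{u\le z^\nu}c_u\chi_d(u)$, where both $z^\nu$ and
$\sum|c_u|$ are $X^{o(1)}$. By Lemma~\ref{lem:moment} and independence, the
sum in question is
\begin{equation}\label{eq:residue}
 X\Res_{s=0}\left(\frac{X^sG(s)Z_1(s)}{s^2}\cdot
 \frac{\EE[L^*(s)\mathbf M]}{\EE[L^*(s)]}\right)+o(X).
\end{equation}

We integrate over the circle $|s|=1/\log X$, on which $X^sG(s)Z_1(s)$ is
bounded. For $|s|\le1/\log X$, $\ell\le z$ and $\ell\nmid Q$, we have
\[
 \log L_\ell(s)=\frac{\lambda(\ell)\bX(\ell)}{\ell^{1/2+s}}
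 +\frac{(\lambda(\ell)^2-2)\bX(\ell)^2}{2\ell^{1+2s}}+O(\ell^{-3/2}).
\]
Put $\delta_\ell=\ell^{-3/2}+\log\ell/(\ell\log X)$, so that
$\sum_{\ell\le z}\delta_\ell=O(1)$. It follows that
\begin{align*}
 \EE[L_\ell(s)]&=1+\frac{\lambda(\ell)^2-1}\ell+O(\delta_\ell),\\
 \EE\Bigl[|L_\ell(s)|\exp\Bigl(-\frac{\lambda(\ell)\bX(\ell)}{\sqrt\ell}\Bigr)\Bigr]
 &=1+\frac{\lambda(\ell)^2-2}{2\ell}+O(\delta_\ell).
\end{align*}
The first expression is within $1/2$ of $1$, because $\ell>100$. By
Rankin--Selberg theory,
$\sum_{\ell\le z}\lambda(\ell)^2/\ell=\log\log z+O(1)$. Therefore
\[
 |\EE[L^*(s)]|\gg1,\qquad
 \EE\bigl[|L^*(s)|\exp(-\mathbf S)\bigr]\ll(\log z)^{-1/2}.
\]
Finally,
\[
 |\mathbf M-\exp(-\mathbf S)|\le2^{-\nu}
 \bigl(\exp(2\mathbf S)+\exp(-2\mathbf S)\bigr),
\]
while $\EE[|L^*(s)|\exp(\pm2\mathbf S)]$ is a product of factors
$1+O(1/\ell)$ and so is at most $(\log X)^{O(1)}$. Thus
$\EE[L^*(s)\mathbf M]\ll(\log z)^{-1/2}$. The residue in \eqref{eq:residue} is
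then $O\bigl(\log X\cdot(\log z)^{-1/2}\bigr)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Lprime}]
It is enough to treat the $d\in\cD$ with $X\le|d|\le2X$. Expand $S(d)^2$ and
sum over all $d\equiv d_0\bmod Q$ with $|d|\le2X$. For distinct primes
$\ell,\ell'\nmid Q$, the sum of $\chi_d(\ell\ell')$ has absolute value at most
$\ell\ell'$, by periodicity. Hence $\sum S(d)^2\ll X\log\log X$. So
$S(d)\le\frac\epsilon4\log\log X$ for all but $o(X)$ values of $d$, and for
these \eqref{eq:positive} gives $M(d)\ge(\log X)^{-\epsilon/4}$.

We have $L'(E_d,1)\ge0$ on $\cD$. This is a standard consequence of the
Gross--Zagier formula, and it also follows from Theorem~\ref{thm:BSD}. So all
terms in Lemma~\ref{lem:mollified} are non-negative. It follows that only
$O(X(\log X)^{-\epsilon/4})$ of the remaining $d$ can have
$L'(E_d,1)>(\log X)^{1/2+\epsilon}$.
\end{proof}

\end{document}
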